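# The Cahn–Hilliard equation in a weak random medium: sharp-interface limit and pinning threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar Cahn–Hilliard equation whose double-well potential is modulated by a time-independent Gaussian field of amplitude $\theta$, correlated on the scale $\varepsilon$ of the interface width. We determine exactly when this disorder disappears from the dynamics in the sharp-interface limit. If $\theta=o(\varepsilon^{3/4})$, all solutions with well-prepared data converge in probability to the Mullins–Sekerka flow as long as that flow is smooth. No convergence of the energies is assumed at positive times. If $\theta\gg\varepsilon^{3/4}$, every smooth interface is a limit of stationary solutions, although the energy still $\Gamma$-converges to the perimeter. Convergence also fails for $\theta$ of order $\varepsilon^{3/4}$. The proof rests on a chaining estimate for the pinning force along all nearly straight curves, and on a maximum principle applied at fixed times.

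## 1. Introduction

The subject of this paper is the Cahn–Hilliard equation with quenched disorder,

$$
\begin{aligned}
\partial_tu&=\Delta w&&\text{in }\mathcal D_T:=(0,T)\times\mathcal D,\\
w&=-\varepsilon\Delta u+\tfrac1\varepsilon\big(1+\theta a(x/\varepsilon)\big)W'(u)&&\text{in }\mathcal D_T,\\
u(0,\cdot)&=u^0_\varepsilon&&\text{on }\mathcal D.
\end{aligned}\tag{1.1}
$$

Here $\mathcal D=\mathbb R^2/\mathbb Z^2$ and $W(u)=\frac14(u^2-1)^2$. The medium is $a=\rho*\xi$, where $\xi$ is spatial white noise on the torus $\mathcal D_L$ of side $L=1/\varepsilon$. The kernel $\rho\in C_c^\infty(B_1)$ is radial with $\int\rho=1$. The amplitude $\theta=\theta_\varepsilon$ satisfies $0\le\theta\le|\log\varepsilon|^{-40}$ throughout.

Equation (1.1) is the $H^{-1}$-gradient flow of

$$
\mathcal E_\varepsilon(u)=\int_{\mathcal D}\Big(\frac\varepsilon2|\nabla u|^2+\frac1\varepsilon\big(1+\theta a(x/\varepsilon)\big)W(u)\Big)dx .
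$$

With high probability $\theta a$ is uniformly small. The $\Gamma$-limit of $\mathcal E_\varepsilon$ is therefore the usual one, $\sigma=2\sqrt2/3$ times the perimeter. We call initial data *well prepared* for a smooth open set $P$ if they converge in $L^1$ to $2\cdot\mathbf 1_P-1$ and their energies converge to $\sigma|\partial P|$.

For $\theta=0$, convergence to the Mullins–Sekerka flow was proved in [2] for specially constructed data, and varifold limits were obtained in [7]. Weak–strong uniqueness for the limit problem is due to [14]. Recently, [12] proved convergence with rates for all well-prepared data. Small noise that is white in time is treated in [4, 5].

For heterogeneous media there is a well-developed static theory; see [8, 22]. The dynamic results concern the Allen–Cahn equation. Convergence to a curvature flow is shown in [16] for slowly varying coefficients, and in [9] for periodic coefficients of period $o(\varepsilon^{3/2})$, under an assumption of energy convergence. Periodic media on the scale of the interface can cause pinning [13]. For sharp interfaces in random media, see [10, 11] on pinning and [15] on homogenization. We know of no earlier sharp-interface limit for the Cahn–Hilliard equation with heterogeneities on the scale of the interface.

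That impurities pin domain walls and obstruct phase ordering was predicted by Huse and Henley [17]. The scaling argument of Larkin and Ovchinnikov [19] suggests a threshold. Measure lengths in units of $\varepsilon$. A piece of interface of length $\ell$ feels a mean random force $\theta\ell^{-1/2}$, and bending it by one unit takes a force $\ell^{-2}$. The two balance at $\ell=\theta^{-2/3}$, where both equal $\theta^{4/3}$. The driving force due to macroscopic curvature is $\varepsilon$. We prove that comparing $\theta^{4/3}$ with $\varepsilon$ gives the exact criterion, without logarithmic corrections:

- If $\theta=o(\varepsilon^{3/4})$, solutions with arbitrary well-prepared data converge to the Mullins–Sekerka flow while it is smooth (Theorem 5.2).
- Every smooth interface with $\max|\kappa|<c_*\liminf\theta^{4/3}/\varepsilon$ is the limit of well-prepared stationary solutions (Theorem 6.2). Hence the condition $\theta=o(\varepsilon^{3/4})$ is necessary (Corollary 6.3).

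The disorder contributes a term of size $\theta/\varepsilon$ to the first variation of the energy. Estimating it in absolute value, as an extension of the homogeneous theory would do, requires $\theta=o(\varepsilon)$. Beyond that range one needs cancellations along an interface which itself depends on the medium. Moreover, (1.1) has no comparison principle. We proceed as follows.

(a) We bound the accumulated pinning force simultaneously along all curves of small coarse-grained total curvature (Lemma 2.1).

(b) At a fixed time, the second equation in (1.1) is of second order and does admit barriers. We build them along curves that follow both the disorder and the chemical potential. A stopping argument on a large subset of the sample space keeps these curves nearly straight (Lemma 3.2). Such an argument is used in time in [4, 5]; here arclength takes the place of time.

(c) The barriers confine the limiting interface between two Lipschitz graphs, each satisfying one half of the Gibbs–Thomson law. The distance between them is controlled by the energy excess (Proposition 4.1). The use of such envelopes goes back to [23].

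(d) A relative energy estimate identifies the limit. We take from [14] the distinction between times of large and small dissipation, and the use of a comparison potential adapted to the weak interface. A pairing with the reference potential also appears in [12]. The coercivity of our functional is a sharp-interface form of the spectral estimate of [3, 6].

(e) Above the threshold we construct barriers with macroscopic curvature, by repeatedly keeping the better of two continuations of a curve. A selection of this kind is used for a lattice model in [11].

Section 2 contains the notation and the probabilistic estimate. Section 3 constructs the barriers, and Section 4 derives the Gibbs–Thomson law. The sharp-interface limit is proved in Section 5, and pinning in Section 6.

## 2. The Cahn–Hilliard equation in a random medium

### 2.1. Notation

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm. For $\varphi$ of mean zero, $\|\varphi\|_{-1}=\|\nabla(-\Delta)^{-1}\varphi\|$. The average of $\varphi$ over $B$ is $(\varphi)_B$. In two dimensions,

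$$
|(\varphi)_{B_r(x)}|\le C|\log r|^{1/2}\|\varphi\|_{H^1(\mathcal D)}\qquad(r\le\tfrac14).\tag{2.1}
$$

The profile $q(z)=\tanh(z/\sqrt2)$ satisfies

$$
q''=W'(q),\qquad 1-q^2=\sqrt2\,q',\qquad W''(q)=2-3\sqrt2\,q',\qquad \int q'^2=\sigma=\frac4{3\sqrt2}.
$$

The fast variable is $y=x/\varepsilon$. We set

$$
\Lambda=|\log\varepsilon|^{1/2},\qquad R=\Lambda^3,\qquad b=(\theta+\varepsilon)\Lambda,\qquad\beta=b^2\Lambda,\qquad r_\varepsilon=\varepsilon^{4/5}.
$$

Then $bR\to0$ and $e^{-R/2}\ll b^2\ll\beta\ll b$. All statements are for small $\varepsilon$, and constants do not depend on $\varepsilon$.

Curves are parametrized by arclength $s$, with tangent $\tau=(\cos\alpha,\sin\alpha)$, normal $\nu=(-\sin\alpha,\cos\alpha)$ and curvature $\kappa=\alpha'$. A smooth boundary $\Gamma=\partial P$ is oriented so that $\nu$ points into $P$. Near $\Gamma$ we use coordinates $X(s,z)=\Gamma(s)+z\nu(s)$, with Jacobian $J=1-\kappa z$. Away from $\Gamma$, $z$ is the signed distance.

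The graph $\Gamma_h=\{z=h(s)\}$ has curvature $k$ if and only if

$$
h''=G[h,k]:=J^{-1}\Big(k\,(J^2+h'^2)^{3/2}-\kappa J^2-\kappa'hh'-2\kappa h'^2\Big),\qquad J=1-\kappa h.\tag{2.2}
$$

### 2.2. The problem

By Gaussian tail bounds on unit squares, there is $K_0$ such that

$$
\Omega_1:=\{\|a\|_{C^2(\mathcal D_L)}\le K_0\Lambda\}
$$

has probability at least $1-\varepsilon^2$. On $\Omega_1$ we have $\|\theta a\|_{C^2}\le K_0b\to0$. For $u^0_\varepsilon\in H^1$, problem (1.1) then has a unique solution. It is smooth for $t>0$, conserves mass, and satisfies

$$
\mathcal E_\varepsilon(u_\varepsilon(t))+\int_{t'}^t\|\nabla w_\varepsilon\|^2=\mathcal E_\varepsilon(u_\varepsilon(t')).\tag{2.3}
$$

The Modica–Mortola theory [21] applies without change. Sequences of bounded energy are precompact in $L^2$, and their limits $u$ take the values $\pm1$. Every weak limit of the energy measures dominates $\sigma\mathcal H^1$ on $\partial^*\{u=1\}$.

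### 2.3. The pinning force

The force exerted by the medium on an interface through $y$ with normal $\nu$ is $\theta\eta(y,\nu)$, where

$$
\eta(y,\nu)=\frac12\int_{-R}^R\nu\cdot\nabla a(y+z\nu)\,q'(z)^2\,dz .
$$

Thus $\eta(\cdot,\nu)=\rho_\nu*\xi$, with $|\rho_\nu|+|\nabla\rho_\nu|\le Ce^{-|y|}$ and $\operatorname{supp}\rho_\nu\subset B_{R+1}$. On $\Omega_1$, the function $\eta$ and its first derivatives in $(y,\nu)$ are bounded by $C\Lambda$.

Let $\ell=L^{1/2}$, $n=\lfloor\ell/2\rfloor$ and $I_j=[(j-1)\ell,j\ell]$. For a $C^1$ curve $\gamma:[0,n\ell]\to\mathcal D_L$ put

$$
Y_j=\operatorname*{osc}_{I_j}\alpha,\qquad S_j=\max_{t\in I_j}\Big|\int_{(j-1)\ell}^t\eta(\gamma,\nu)\,ds\Big|\qquad(1\le j\le n).
$$

**Lemma 2.1.** *There are a constant $K_1$ and an event $\Omega_2\subset\Omega_1$, with $\mathbb P[\Omega_2]\ge1-2\varepsilon^2$, on which every curve with $\sum_jY_j\le\frac12$ satisfies $\sum_jS_j\le K_1\ell^{3/2}$.*

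*Proof.* **1.** Normalize $\alpha(0)\in[0,2\pi)$. The *type* of a curve consists of a point $y_0\in\mathbb Z^2\cap[0,L+1]^2$ within distance $1$ of $\gamma(0)$, and the integers

$$
i_j=\lfloor\ell\alpha((j-1)\ell)\rfloor,\qquad m_j=\lceil\ell Y_j\rceil+1 .
$$

We have $|\alpha-i_j/\ell|\le m_j/\ell$ on $I_j$, as well as $|i_{j+1}-i_j|\le m_j$ and $\sum m_j\le2\ell$. So there are at most $e^{C\ell}$ types. Let $\nu_j$ be the normal for the angle $i_j/\ell$. On $\Omega_1$, replacing $\nu$ by $\nu_j$ on $I_j$ changes $\sum S_j$ by at most $C\Lambda\ell\le\ell^{3/2}$.

**2.** Fix a type. After this replacement, $\sup_\gamma\sum S_j$ is the supremum of the centered Gaussian family

$$
Z(\gamma,\chi)=\sum_j\int_{I_j}\chi(s)\,\eta(\gamma(s),\nu_j)\,ds,\qquad\chi=\sum_j\pm\mathbf 1_{[(j-1)\ell,t_j]},\quad t_j\in I_j .
$$

Since $|\gamma(s)-\gamma(s')|\ge|s-s'|/2$, Schur's test and the bounds on $\rho_\nu$ give $\|Z\|_{L^2(\Omega)}\le C\ell$. For $\|\gamma-\tilde\gamma\|_\infty\le1$ they also give

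$$
\|Z(\gamma,\chi)-Z(\tilde\gamma,\tilde\chi)\|_{L^2(\Omega)}\le C\|\chi-\tilde\chi\|_{L^2}+C\ell\|\gamma-\tilde\gamma\|_\infty .
$$

Let $0<t\le1$. The functions $\chi$ have a $t\ell$-net in $L^2$ with $(C/t^2)^n$ elements. Next, subtract from $\gamma$ the polygon which starts at $y_0$ and has angles $i_j/\ell$. The difference has slope at most $m_j/\ell$ on $I_j$. After a change of parameter it is $1$-Lipschitz on an interval of length at most $2\ell$. So the curves have a uniform $t$-net with $e^{C\ell/t}$ elements.

**3.** Dudley's entropy bound [1, Theorem 1.3.3] yields

$$
\mathbb E\sup Z\le C\ell\int_0^1(\ell/t)^{1/2}dt\le C\ell^{3/2}.
$$

By the Borell–TIS inequality [1, Theorem 2.1.1], the supremum exceeds its mean by $K\ell^{3/2}$ with probability at most $e^{-K^2\ell/C}$. Take $K$ large and sum over the types. $\square$

The convergence theorem uses no property of the medium other than membership in $\Omega_2$. Along a sequence $\varepsilon\to0$, "on $\Omega_2$" means that an arbitrary medium from $\Omega_2$ is chosen for each $\varepsilon$.

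## 3. Barriers

We first remove the chemical potential from the bulk. For smooth $\tilde w$ on $\mathcal D$, let $m=(2-\Delta)^{-1}[\varepsilon\tilde w(\varepsilon\,\cdot)]$ on $\mathcal D_L$. The kernel of $(2-\Delta)^{-1}$ lies in $L^2$, so (2.1) gives

$$
\|m\|_{C^1}\le C\varepsilon\big(\Lambda\|\nabla\tilde w\|+|(\tilde w)_{\mathcal D}|\big).\tag{3.1}
$$

In terms of $\tilde u=u(\varepsilon\,\cdot)-m$, the inequality

$$
-\varepsilon\Delta u+\tfrac1\varepsilon\big(1+\theta a(x/\varepsilon)\big)W'(u)\ge\tilde w\tag{3.2}
$$

reads

$$
\mathcal F(\tilde u):=-\Delta\tilde u+(1+\theta a)W'(\tilde u+m)-2m\ge0 .
$$

The force that $m$ exerts on an interface is

$$
H(y,\nu)=3\sqrt2\int_{\mathbb R}m(y+z\nu)\,q'(z)^2\,dz .
$$

In the next lemma, $a$ and $m$ are extended periodically to $\mathbb R^2$.

**Lemma 3.1.** *Let the medium be in $\Omega_1$, and let $\|m\|_{C^1}\le C_0b$. In some Cartesian frame, let $\gamma$ be a curve with $|\alpha|\le\frac12$, $|\kappa|+|\kappa'|\le C_0b$ and*

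$$
\sigma\kappa\le\theta\eta(\gamma,\nu)+H(\gamma,\nu)-4\beta.\tag{3.3}
$$

*Let $\Sigma$ be the vertical strip spanned by $\gamma$, narrowed by $3R$ on each side. Then there is $\phi\in C^2(\Sigma)$ with*

$$
|\phi|\le1,\qquad\mathcal F(\phi-\beta)<0 .
$$

*At distance at least $R$ from $\gamma$, $\phi$ equals $1$ above $\gamma$ and $-1$ below. It depends continuously on $\gamma\in C^2$, in the uniform norm.*

*Proof.* **1.** Since $bR\to0$, normal coordinates $(s,z)$ are valid for $|z|\le R$. Evaluate $a$ and $m$ at $\gamma(s)+z\nu(s)$, and define for all $z\in\mathbb R$

$$
f=\kappa q'+\theta aq''-3\sqrt2\,mq',\qquad g(s)=\int fq'\,dz,\qquad f^\perp=f-\sigma^{-1}gq' .
$$

Integration by parts gives $g=\sigma\kappa-\theta\eta-H+O(e^{-R})$. Multiply $f^\perp$ by a cutoff in $s$ which acts only within unit distance of the ends of $\gamma$.

The operator $\mathcal L_0=-\partial_z^2+W''(q)$ is nonnegative on $L^2(\mathbb R)$. Its kernel is spanned by $q'$, and it has a spectral gap. Hence

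$$
\psi=-\int_0^\infty e^{t\partial_s^2}e^{-t\mathcal L_0}f^\perp\,dt
$$

solves $(-\partial_s^2+\mathcal L_0)\psi=-f^\perp$, and $\sup_s\|\psi(s,\cdot)\|_{L^2}\le Cb$. Local elliptic estimates give $|\psi|\le Cb$.

We have $|f^\perp|\le Cbq'$ and $|\nabla f^\perp|\le Cb(1+|z|)q'$. Comparison with a multiple of $(1+|z|)e^{-\sqrt2|z|}$ for large $|z|$, followed by Schauder estimates, gives

$$
|\psi|+|D\psi|+|D^2\psi|\le Cb(1+|z|)q' .
$$

**2.** Let $\phi=q+\psi$ for $|z|\le R/2$, and interpolate with a smooth cutoff to $\operatorname{sign}z$ for $|z|\ge R$. Since $1-|q|\ge q'/\sqrt2$ and $bR\to0$, we have $|\phi|\le1$. Continuity in $\gamma$ follows from the formula for $\psi$.

Use $\Delta=\partial_z^2-\kappa J^{-1}\partial_z+J^{-2}\partial_s^2+z\kappa'J^{-3}\partial_s$ and

$$
W'(q+m)-2m=q''-3\sqrt2\,mq'+O(b^2).
$$

This gives $\mathcal F(\phi)=\sigma^{-1}gq'+O(b^2)$, where $q'$ is read as $0$ for $|z|\ge R$. Therefore

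$$
\mathcal F(\phi-\beta)=\sigma^{-1}(g+4\beta)q'-2\beta+O(b^2).
$$

This is negative by (3.3). $\square$

From here to the end of Section 5 we assume

**(A)** $\quad\theta=o(\varepsilon^{3/4})$.

In particular $\beta=o(\varepsilon)$. The next lemma is a maximum principle for the minus phase in which the disorder no longer appears. We use the convention $\max\emptyset=-\infty$.

**Lemma 3.2.** *Assume (A). On $\Omega_2$, let smooth functions $u_\varepsilon,\tilde w_\varepsilon$ satisfy (3.2), with $\tilde w_\varepsilon\rightharpoonup\tilde w$ in $H^1$. Let $N_\varepsilon=\{u_\varepsilon\le\frac9{10}\}$, and let $N'_\varepsilon$ be its closed $r_\varepsilon$-neighborhood. For $x_0\in\mathcal D$, $r<\frac1{100}$ and a unit vector $e$, put*

$$
k=\tfrac2\sigma(\tilde w)_{B_{5r}(x_0)},\qquad d=\|\nabla\tilde w\|_{L^2(B_{5r}(x_0))},\qquad\Pi(x)=e\cdot(x-x_0)-\tfrac k2\big(e^\perp\cdot(x-x_0)\big)^2 .
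$$

*There are absolute constants $c_0,C$ such that, if $r(|k|+d)\le c_0$, then for all compact $Q_\varepsilon\subset\overline{B_r(x_0)}$*

$$
\max_{N_\varepsilon\cap Q_\varepsilon}\Pi\le\max_{N'_\varepsilon\cap\partial Q_\varepsilon}\Pi+Cr^2(d+rk^2)+o(1).\tag{3.4}
$$

*Proof.* Take $x_0=0$ and $e=(0,1)$. By (3.1), $\|m\|_{C^1}\le Cb$.

**1.** We claim that

$$
\tilde u_\varepsilon>-1-\beta\ \text{ everywhere},\qquad\tilde u_\varepsilon>1-\beta\ \text{ outside }N'_\varepsilon/\varepsilon.\tag{3.5}
$$

For constants $t\le-1-\beta$ we have $\mathcal F(t)<0$. Evaluating $\mathcal F(\tilde u_\varepsilon)\ge0$ at a minimum point gives the first bound.

For the second, note that $\mathcal F(1-\beta/2)<0$ and that $W''>1.4$ on $[\frac9{10},\infty)$. A point outside $N'_\varepsilon/\varepsilon$ is the center of a ball of radius $R$ on which $\tilde u_\varepsilon+m>\frac9{10}$. On this ball $\psi=1-\beta/2-\tilde u_\varepsilon$ satisfies $\psi\le1$, and $\Delta\psi\ge\psi$ wherever $\psi>0$. So $\psi\le Ce^{-R/2}<\beta/2$ at the center.

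**2.** For $|c|\le2r$, let $\gamma_c$ solve

$$
\sigma\alpha'=\theta\eta(\gamma,\nu)+H(\gamma,\nu)-4\beta,\qquad\gamma(0)=(0,cL),\quad\alpha(0)=0,\qquad|s|\le\tfrac32rL.\tag{3.6}
$$

Then $|\kappa|+|\kappa'|\le Cb$. We consider $s\ge0$; the other direction is the same. Let $s_*$ be the first $s$ at which $\sum Y_j$, computed for $\gamma_c|_{[0,s]}$, reaches $\frac14$. Put $s_*=\frac32rL$ if there is no such $s$. Up to $s_*$, the curve $\varepsilon\gamma_c$ is a $1$-Lipschitz graph in the square $(-\frac52r,\frac52r)^2$.

Along every $1$-Lipschitz graph in $(-3r,3r)^2$, integration on vertical lines and Poincaré's inequality give

$$
\int|\tilde w-\tfrac\sigma2k|\le Crd,\qquad\int|\tilde w_\varepsilon-\tilde w|^2\le C\|\tilde w_\varepsilon-\tilde w\|\,\|\tilde w_\varepsilon-\tilde w\|_{H^1}\to0 .
$$

Moreover,

$$
H(y,\nu)=2\varepsilon\int\tilde w_\varepsilon(\varepsilon y+\varepsilon y')\pi_\nu(y')\,dy'
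$$

for a probability density $\pi_\nu\le Ce^{-|y'|}$. Apply the two bounds to the translates of $\varepsilon\gamma_c$ by $\varepsilon y'$. Translates with $\varepsilon|y'|>r/2$ have exponentially small total weight. Uniformly in $c$ we obtain

$$
\int_0^{s_*}|H-4\beta-\varepsilon\sigma k|\,ds\le Crd+o(1).\tag{3.7}
$$

Continue the curve as a straight line after $s_*$. Lemma 2.1 and (A) give

$$
\theta\sum_jS_j\le K_1\theta\varepsilon^{-3/4}=o(1).
$$

By (3.6) and (3.7), it follows that $\sum Y_j\le Cr(|k|+d)+o(1)$. This is less than $\frac14$ if $c_0$ is small, so $s_*=\frac32rL$.

The same estimates now show that $\alpha(s)=\varepsilon ks+O(rd)+o(1)$. Integrating, we get $|\Pi-c|\le Cr^2(d+rk^2)+o(1)$ on $\varepsilon\gamma_c$.

**3.** Let $\phi_c$ be the function of Lemma 3.1 for $\gamma_c$. We regard it and $\tilde u_\varepsilon$ as functions of $x\in\overline{B_r}$. By Step 2 there is $\varpi=Cr^2(d+rk^2)+o(1)$ such that $\phi_c=1$ where $\Pi>c+\varpi$, and $\phi_c=-1$ where $\Pi<c-\varpi$. Also $\phi_{2r}\equiv-1$ and $\phi_{-2r}\equiv1$ on $\overline{B_r}$.

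Let $c_1=\max_{N'_\varepsilon\cap\partial Q_\varepsilon}\Pi$. For $c>c_1+\varpi$, (3.5) gives $\tilde u_\varepsilon>\phi_c-\beta$ on $\partial Q_\varepsilon$. For $c=2r$ this inequality holds on all of $Q_\varepsilon$.

Now decrease $c$. A first contact would occur at an interior point, and there

$$
0\le\mathcal F(\tilde u_\varepsilon)\le\mathcal F(\phi_c-\beta)<0 .
$$

So the inequality holds on $Q_\varepsilon$ for all $c\in[-2r,2r]$ with $c>c_1+\varpi$. In particular $u_\varepsilon>\frac9{10}$ wherever $\phi_c=1$. This gives (3.4), including the case $c_1=-\infty$. $\square$

To use (3.4) we need circles that avoid the transition layers. The following clearing-out lemma provides them. Its proof is a perturbation of Modica's gradient bound [20], as in [18].

**Lemma 3.3.** *Assume (A), and let the medium be in $\Omega_1$. Let $u$ be smooth, with chemical potential $w$, and let $\mathcal E_\varepsilon(u)+\|\nabla w\|\le C_0$. Call a radius $\varrho$ **free** at $x$ if $|u|>\frac9{10}$ on the closed $r_\varepsilon$-neighborhood of $\partial B_\varrho(x)$. For $2r_\varepsilon\le r\le\frac18$ and $\varepsilon\le\varepsilon_0(C_0)$,*

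$$
\big|\{\varrho\in(0,r):\varrho\text{ is not free at }x\}\big|\le C\,\mathcal E_\varepsilon\big(u;B_{2r}(x)\big),\tag{3.8}
$$

*with an absolute constant $C$.*

*Proof.* **1.** Integrating the equation for $w$ and using $|W'|\le C(\sqrt W+W)$ gives $|(w)_{\mathcal D}|\le C\varepsilon^{-1/2}$. With $\tilde w=w$ we thus have $\|m\|_{C^1}\le C\varepsilon^{1/2}$ and $\mathcal F(\tilde u)=0$. The maximum principle and elliptic estimates give

$$
|\tilde u|\le1+C\varepsilon^{1/2},\qquad|\nabla\tilde u|\le C,\qquad\Delta\tilde u=W'(\tilde u)+f\quad\text{with }\|f\|_{C^1}\le C\varepsilon^{1/2}.
$$

Let $V(t)=\vartheta(2-t^2)$ with $0<\vartheta\le1$. Suppose that $\Theta=\frac12|\nabla\tilde u|^2-W(\tilde u)-V(\tilde u)$ has a positive maximum. At the maximum point $|\nabla\tilde u|^2\ge\vartheta$, and $\nabla\Theta=0$ gives $|D^2\tilde u|^2\ge(W'+V')^2$. Since $W'V'\ge-C\varepsilon^{1/2}$,

$$
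0\ge\Delta\Theta\ge(W'+V')(V'-f)+2\vartheta|\nabla\tilde u|^2+\nabla f\cdot\nabla\tilde u\ge2\vartheta^2-C\varepsilon^{1/2}.
$$

This fails if $\vartheta$ is a large multiple of $\varepsilon^{1/4}$. Hence $\frac12|\nabla\tilde u|^2\le W(\tilde u)+C\varepsilon^{1/4}$.

**2.** Put $\tilde e=\frac12|\nabla\tilde u|^2+W(\tilde u)$. The identity

$$
\operatorname{div}\big(\tilde e\,y-(y\cdot\nabla\tilde u)\nabla\tilde u\big)=2W(\tilde u)-f\,y\cdot\nabla\tilde u
$$

and Step 1 show that, about any center,

$$
\frac d{d\varrho}\Big(\frac1\varrho\int_{B_\varrho}\tilde e\Big)\ge-C\varepsilon^{1/4}-C\varepsilon^{1/2}\varrho .
$$

If $|u(x')|\le\frac9{10}$, the gradient bound gives $\int_{B_1(x'/\varepsilon)}\tilde e\ge c$. Integrate up to $\varrho=\varepsilon^{-1/5}$. Passing from $\tilde u$ back to $u$ costs a constant factor and an error $O(\varepsilon\varrho^2)$. Thus $\mathcal E_\varepsilon(u;B_{r_\varepsilon}(x'))\ge cr_\varepsilon$.

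A maximal $5r_\varepsilon$-separated set of non-free radii gives equally many disjoint balls of this kind in $B_{2r}(x)$. This proves (3.8). $\square$

## 4. The Gibbs–Thomson law

Let $P$ be a smooth open set with $\Gamma=\partial P\ne\emptyset$, and let $U=2\cdot\mathbf 1_P-1$. Constants in this section depend on $\Gamma$ only through bounds for its length, its $C^3$ norm and the width of a tubular neighborhood.

**Proposition 4.1.** *Assume (A). For all $M,\delta_*>0$ there is $\delta>0$ with the following property. On $\Omega_2$, let $u_\varepsilon$ be smooth, with chemical potentials $w_\varepsilon$, and suppose that*

$$
\|\nabla w_\varepsilon\|\le M,\qquad u_\varepsilon\to u\text{ in }L^1,\qquad\mathcal E_\varepsilon(u_\varepsilon)\to\mathsf E,\qquad\|u-U\|_{L^1}\le\delta,\qquad\mathsf E\le\sigma|\Gamma|+\delta .
$$

*Then a subsequence of $w_\varepsilon$ converges weakly in $H^1$ to some $w$. Moreover, there is a Lipschitz function $h$ on $\Gamma$ such that, with $\mathcal X:=\mathsf E-\sigma|\Gamma_h|$ and $k(s):=\frac2\sigma w(X(s,h(s)))$:*

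i) *$\mathcal X\ge0$ and $\|h\|_{W^{1,\infty}}+\mathcal X\le\delta_*$;*

ii) *$u=1$ in $\{z>h\}$ and $u=-1$ in $\{z<h-\mathcal X^2\}$;*

iii) *$h''-G[h,k]$ is a measure of total variation at most $\mathcal X$.*

*Proof.* Along a subsequence, the energy measures converge to some $\lambda$. The sets $\{u_\varepsilon\le\frac9{10}\}$ and $\{u_\varepsilon\ge-\frac9{10}\}$ converge in Hausdorff distance to closed sets $A_-$ and $A_+$. These cover $\mathcal D$, and $u=\pm1$ outside $A_\mp$. Put $Z=A_+\cap A_-$.

Testing $Du$ with an extension of $\nu$ supported in $\{|z|<\delta_1\}$ gives, for small $\delta_1$,

$$
\lambda(\{|z|\ge\delta_1\})\le C\delta/\delta_1.\tag{4.1}
$$

In the situation of Lemma 3.2, with $Q$ fixed, (3.4) yields

$$
\max_{A_-\cap Q}\Pi\le\max_{A_-\cap\partial Q}\Pi+Cr^2(d+rk^2).\tag{4.2}
$$

**1.** *The mean of $w_\varepsilon$.* By the symmetry $(u,w)\mapsto(-u,-w)$ we may assume $(w_\varepsilon)_{\mathcal D}\ge0$. Then (3.2) holds with $\tilde w_\varepsilon=w_\varepsilon-(w_\varepsilon)_{\mathcal D}$, which converges weakly along a subsequence.

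By (2.1) there is $r_1=r_1(M,\Gamma)$ for which Lemma 3.2 applies and $P$ contains a ball $B_{3r_1}(x)$. Let $\delta$ be small. By (3.8), (4.1) and the $L^1$ bound, there is a free radius in $(r_1/2,r_1)$ such that $u_\varepsilon>\frac9{10}$ near the circle. Apply (3.4) to the enclosed disc. It shows that $B_{r_1/2}(x)$ misses $A_-$.

Translate this ball until it touches $A_-$ at a point $x_0$, and let $e$ be its inner normal there. Near $x_0$,

$$
e\cdot(x-x_0)\le|x-x_0|^2/r_1\qquad\text{on }A_-.
$$

Suppose that $(w_\varepsilon)_{\mathcal D}\ge K_2$ along a subsequence, with $K_2$ large. Then (3.2) also holds with $\tilde w_\varepsilon+K_2$. Take $r=K_2^{-2}$, so that $K_2\le k\le3K_2$ by (2.1). Let $Q$ be the square of side $r$ centered at $x_0$ and aligned with $e$. Its top side misses $A_-$, and (4.2) gives

$$
0=\Pi(x_0)\le r^2\Big(\frac1{2r_1}-\frac{K_2}8+C(M+9)\Big).
$$

This is false for a sufficiently large $K_2=K_2(M,\Gamma)$. Hence $w_\varepsilon\rightharpoonup w$ along a subsequence, with $\|w\|_{H^1}\le C(M,\Gamma)$. From now on we use Lemma 3.2 for $\pm(u_\varepsilon,w_\varepsilon)$. It applies at all radii $r\le r_0(M,\Gamma)$.

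**2.** *Localization.* For $x\in Z$ and $r\le r_0$ we have $\lambda(\overline{B_{2r}(x)})\ge cr$, with an absolute $c>0$. Otherwise (3.8) provides a free radius in $(r/2,r)$. The sign of $u_\varepsilon$ is constant near that circle, so (3.4) gives $x\notin A_-$ or $x\notin A_+$.

By the standard density theorem, $\lambda\ge c_1\mathcal H^1$ on $Z$, with an absolute $c_1>0$. By (4.1), $Z\subset\{|z|<2\delta_1\}$ once $\delta$ is small in terms of $\delta_1$.

The complement of $Z$ is the disjoint union of the open sets $\mathcal D\setminus A_-$ and $\mathcal D\setminus A_+$. Connectedness and $\|u-U\|_{L^1}\le\delta$ therefore give $A_-\subset\{z<2\delta_1\}$ and $A_+\subset\{z>-2\delta_1\}$. For $|z|\le2\delta_1$ define

$$
h_+(s)=\max\{z:X(s,z)\in A_-\},\qquad h_-(s)=\min\{z:X(s,z)\in A_+\}.
$$

Then $h_-\le h_+$, and both graphs lie in $Z$. Also $u=1$ above $h_+$ and $u=-1$ below $h_-$.

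**3.** *One-sided inequalities.* Write $h=h_+$, $\gamma(s)=X(s,h(s))$ and $\omega(t)=\sup_{|s-s'|\le t}|h(s)-h(s')|$. Let $r$ be small, and suppose that $\omega(2r)\le r/4$. Apply (4.2) with center $\gamma(s)$, radius $2r$, and

$$
Q=X\big([s-r,s+r]\times[h(s)-r,h(s)+r]\big).
$$

Take for $e$ the upward normal to the chord from $\gamma(s-r)$ to $\gamma(s+r)$, and denote the parameters of Lemma 3.2 by $k_r(s),d_r(s)$.

On $Q$, the function $\Pi$ increases with $z$. The top side of $Q$ misses $A_-$. On the bottom side $\Pi\le-r/2$, whereas $\Pi(\gamma(s\pm r))\ge-r/3$. Hence

$$
\Pi(\gamma(s'))\le\max_\pm\Pi(\gamma(s\pm r))+Cr^2(d_r+rk_r^2)\qquad(|s'-s|\le r).\tag{4.3}
$$

By (2.1), $|k_r|\le C|\log r|^{1/2}$, and $X$ is affine on $Q$ up to $O(r^2)$. So $h$ exceeds its linear interpolant on $[s-r,s+r]$ by at most $Cr^{3/2}$. This implies

$$
\omega(r)\le\tfrac12\omega(2r)+Cr^{3/2}.
$$

Iterate dyadically, starting from a scale $r_2$ and the bound $\omega(r_2)\le4\delta_1$. We find that $h$ is Lipschitz with constant $C(\delta_1/r_2+r_2^{1/2})$. Choosing first $r_2$ and then $\delta_1$ makes this as small as we wish. It also preserves the condition $\omega(2r)\le r/4$ during the iteration.

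Now take $s'=s$ in (4.3). Let $D_r^2$ denote the symmetric second difference quotient, and put $a_\pm=e^\perp\cdot(\gamma(s\pm r)-\gamma(s))/r$. Then

$$
e\cdot D_r^2\gamma\ge\min_\pm(k_ra_\pm^2)-C(d_r+rk_r^2).
$$

We have $D_r^2\gamma=(D_r^2h)\nu+B_r$ with $B_r$ bounded. At points of differentiability of $h$, as $r\to0$,

$$
B_r\to\kappa J\nu-(\kappa'h+2\kappa h')\tau,\qquad e\to\frac{J\nu-h'\tau}{(J^2+h'^2)^{1/2}},\qquad a_\pm^2\to J^2+h'^2 .
$$

Furthermore, $d_r+rk_r^2\to0$ uniformly, and $k_r$ converges in $L^2(\Gamma)$ to the trace $k_+$ of $\frac2\sigma w$ on the graph. Divide by $e\cdot\nu$ and let $r\to0$. With the symmetric statement for $h_-$, we obtain in distributions

$$
h_+''\ge G_+:=G[h_+,k_+],\qquad h_-''\le G_-:=G[h_-,k_-].\tag{4.4}
$$

**4.** *The energy excess.* Let $I=\{h_+>h_-\}$. Over $\Gamma\setminus I$ the two graphs coincide and separate the phases. There they carry $\lambda$-mass at least $\sigma$ per unit length.

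For almost every $s\in I$, the normal segment through $s$ meets $\partial^*\{u=1\}$. It also meets $Z$ at a different point, which lies on one of the two graphs. The projection onto $\Gamma$ has Lipschitz constant $1+C\delta_1$. So the part of the tube over $I$ has $\lambda$-mass at least $(\sigma+c_1)(1-C\delta_1)|I|$.

Since $\|h\|_{W^{1,\infty}}$ is small, we conclude that

$$
\tfrac{c_1}2|I|\le\mathcal X\le\delta+C\delta_1.\tag{4.5}
$$

**5.** *The gap.* Let $g=h_+-h_-$ and $S=\|G_+-G_-\|_{L^1}$. The nonnegative measures $h_+''-G_+$ and $G_--h_-''$ add up to $g''-(G_+-G_-)$. So their total mass is at most $S$.

The negative part of $g''$ has mass at most $S$, and $g$ is periodic on each component of $\Gamma$. Hence $|g'|\le S$. By (4.5), $g$ vanishes somewhere on each component, so $g\le|I|S$.

Almost everywhere outside $I$ we have $G_+=G_-$. On $I$,

$$
|G_+-G_-|\le C(1+|k_+|)(g+|g'|)+C|k_+-k_-| .
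$$

Integration along normals gives $\|k_+-k_-\|_{L^1}\le C\|\nabla w\|\,\|g\|_{L^1}^{1/2}$. Since $k_+$ is bounded in $L^2$,

$$
S\le C|I|^{1/2}S+C|I|S^{1/2}.
$$

As $|I|$ is small, this gives $S\le C\mathcal X^2$ and $g\le C\mathcal X^3$. Assertions i)–iii) follow on decreasing $\delta_1$ and $\delta$. $\square$

## 5. Sharp-interface limit

The Mullins–Sekerka problem asks for interfaces $\Gamma_t=\partial P_t$ and a continuous potential $v$ with

$$
\Delta v=0\ \text{ in }\mathcal D\setminus\Gamma_t,\qquad2v=\sigma\kappa\ \text{ and }\ [\partial_\nu v]=-2V\ \text{ on }\Gamma_t.\tag{5.1}
$$

Here $V$ is the velocity in the direction $\nu$, and $[\cdot]$ is the inner trace minus the outer one. We assume:

**(B)** Problem (5.1) has a solution on $[0,T]$ with smooth nonempty $\Gamma_t$, and $v$ is smooth up to the moving interface from either side.

With $U=2\cdot\mathbf 1_{P_t}-1$ we then have $\partial_tU=\Delta v$ and

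$$
\frac d{dt}\sigma|\Gamma_t|=-\|\nabla v\|^2,\qquad(\nabla v,\nabla\psi)=2\int_{\Gamma_t}V\psi\,ds\quad(\psi\in H^1).\tag{5.2}
$$

Fix a time. Let $u$ take the values $\pm1$ and have the same mean as $U$, and let $w,p\in H^1$. Define the relative energy and its production rate by

$$
\begin{aligned}
\mathcal N&=\mathsf E-\sigma|\Gamma|-(u-U,v)+K\|u-U\|_{-1}^2,\\
\mathcal R&=-\tfrac12\|\nabla w\|^2-\tfrac12\|\nabla p\|^2+(\nabla p,\nabla v)-(u-U,\partial_tv)-2K(p-v,u-U).
\end{aligned}
$$

**Lemma 5.1.** *Assume (B). There are $K,\delta_*,c,C>0$, depending only on the solution in (B), with the following property. Suppose that i)–iii) of Proposition 4.1 hold, and that $p$ is harmonic in every open set on which $u$ is constant. Then*

$$
\mathcal N\ge c\big(\mathcal X+\|h\|_{H^1}^2+\|u-U\|_{-1}^2\big),\qquad\mathcal R\le C\mathcal N .
$$

*Proof.* Put $\mathcal Y=\mathcal X+\|h\|_{H^1}^2$. Let $\zeta(z)$ be a fixed cutoff, supported in the tubular neighborhood and equal to $1$ near $0$. By ii), every bounded $\psi$ satisfies

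$$
(u-U,\psi)=-2\int_\Gamma\int_0^{h}\psi J\,dz\,ds+O(\mathcal X^2\|\psi\|_\infty).\tag{5.3}
$$

**1.** We have $|\Gamma_h|\ge|\Gamma|-\int\kappa h+\frac13\|h'\|^2$. By (5.3) and $2v=\sigma\kappa$,

$$
-(u-U,v)=\sigma\int\kappa h+O(\|h\|^2+\mathcal X^2).
$$

Taking $\psi=h\zeta/J$ in (5.3) gives

$$
\|h\|^2\le C\|u-U\|_{-1}\|h\|_{H^1}+C\mathcal X^2 .
$$

The lower bound for $\mathcal N$ follows by Young's inequality, for $K$ large and $\delta_*$ small.

**2.** Let $\Phi$ be the bi-Lipschitz map $X(s,z)\mapsto X(s,z+h(s)\zeta(z))$, extended by the identity. Define

$$
g(s)=v(X(s,h(s)))-v(X(s,0)),\qquad\varphi=(v+g\zeta)\circ\Phi^{-1}.
$$

Then $\varphi$ is Lipschitz, $\varphi=v$ on $\Gamma_h$, and $|\varphi-v|\le C|h(s)|$. Also $\|g\|_{H^1}\le C\|h\|_{H^1}$ and $|D\Phi-\mathrm{Id}|\le C(|h|+|h'|)$. A change of variables and (5.2) give, for $\psi\in H^1$,

$$
(\nabla\varphi,\nabla\psi)=2\int_\Gamma V\,\psi\circ\Phi\,ds+O(\|\nabla\psi\|\,\|h\|_{H^1}).\tag{5.4}
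$$

The function $p$ is harmonic outside the strip $\{h-\mathcal X^2\le z\le h\}$. The Lipschitz function $v-\varphi$ vanishes on $\Gamma_h$. Cutting it off near the strip changes its gradient by $O(\mathcal X)$ in $L^2$. Hence

$$
|(\nabla p,\nabla(v-\varphi))|\le C\mathcal X\big(1+\|\nabla(p-\varphi)\|\big).
$$

We combine this with the identity

$$
\begin{aligned}
&-\tfrac12\|\nabla w\|^2-\tfrac12\|\nabla p\|^2+(\nabla p,\nabla\varphi)\\
&\qquad=-\tfrac12\|\nabla(w-\varphi)\|^2-\tfrac12\|\nabla(p-\varphi)\|^2-(\nabla\varphi,\nabla(w-\varphi)),
\end{aligned}
$$

and with (5.4) for $\psi=w-\varphi$. The first three terms of $\mathcal R$ are then at most

$$
-\tfrac14\|\nabla(w-\varphi)\|^2-\tfrac14\|\nabla(p-\varphi)\|^2-\int_\Gamma V\big(\sigma(k-\kappa)-2g\big)\,ds+C\mathcal Y .
$$

**3.** Differentiating $2v=\sigma\kappa$ along the flow gives, on both sides of $\Gamma$,

$$
\partial_tv+V\partial_zv=\tfrac\sigma2(V''+\kappa^2V)+O(|z|).
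$$

By (5.3),

$$
-(u-U,\partial_tv)=\sigma\int h(V''+\kappa^2V)-2\int Vg+O(\mathcal Y).
$$

For the last term of $\mathcal R$, write $p-v=(p-\varphi)+(\varphi-v)$ and use (5.3). It is at most $\frac14\|\nabla(p-\varphi)\|^2+C\|u-U\|_{-1}^2+C\mathcal Y$.

The terms containing $g$ cancel, and we arrive at

$$
\mathcal R\le-\tfrac14\|\nabla(w-\varphi)\|^2+\sigma\langle\mu,V\rangle+C\mathcal N,\qquad\mu:=h''+\kappa^2h+\kappa-k.\tag{5.5}
$$

**4.** Expanding (2.2) gives

$$
G[h,k]=k-\kappa-\kappa^2h+O\big(h^2+h'^2+|k-\kappa|(|h|+|h'|)\big).
$$

By iii), the total variation of $\mu$ therefore satisfies

$$
|\mu|(\Gamma)\le C\mathcal Y+C\|h\|_{H^1}\|k-\kappa\|.\tag{5.6}
$$

On $\Gamma$ we have $\frac\sigma2(k-\kappa)=(w-\varphi)\circ\Phi+g$. The trace and Poincaré inequalities give

$$
\|k-\kappa\|\le C\Big(\|\nabla(w-\varphi)\|+\|h\|+\Big|\int_\Gamma(k-\kappa)\Big|\Big).
$$

Testing $\mu$ with $1$ bounds the last integral by $C\|h\|+|\mu|(\Gamma)$. For small $\delta_*$, (5.6) then yields

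$$
\|k-\kappa\|\le C\big(\|\nabla(w-\varphi)\|+\|h\|_{H^1}+\mathcal X\big).
$$

Insert this into (5.6) and (5.5). Young's inequality and Step 1 finish the proof. $\square$

We can now prove the first main result.

**Theorem 5.2.** *Assume (A) and (B). On $\Omega_2$, let $(u_\varepsilon,w_\varepsilon)$ solve (1.1) with data that are well prepared for $P_0$. Then*

$$
\sup_{t\le T}\|u_\varepsilon(t)-U(t)\|+\sup_{t\le T}\big|\mathcal E_\varepsilon(u_\varepsilon(t))-\sigma|\Gamma_t|\big|+\|\nabla(w_\varepsilon-v)\|_{L^2(\mathcal D_T)}\to0 .
$$

*Since $\mathbb P[\Omega_2]\ge1-2\varepsilon^2$, this convergence holds in probability whenever the data, which may depend on the medium, are well prepared in probability.*

*Proof.* **1.** By (2.3), $u_\varepsilon$ is bounded in $C^{1/2}([0,T];H^{-1})$, and its values lie in a precompact subset of $L^2$. Along a subsequence,

$$
u_\varepsilon\to u\text{ in }C([0,T];L^2),\qquad\nabla w_\varepsilon\rightharpoonup\nabla p\text{ in }L^2(\mathcal D_T),\qquad\mathcal E_\varepsilon(u_\varepsilon(t))\to\mathsf E(t)\text{ for all }t.
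$$

The last limit comes from Helly's theorem. We have $|u|=1$, $\partial_tu=\Delta p$ and $\int(u-U)=0$.

For almost every $t$, the function $u$ is differentiable in $H^{-1}$ at $t$, with derivative $\Delta p(t)$. Suppose that $u(t)$ is constant on an open set, and let $\psi\ge0$ be a test function supported there. Since $|u|\le1$, the function $(u(\cdot),\psi)$ has an extremum at $t$. So $p(t)$ is harmonic in that set.

Let $D(t)=\liminf\|\nabla w_\varepsilon(t)\|^2$. Fatou's lemma and weak lower semicontinuity give

$$
\mathsf E(t)+\frac12\int_{t'}^t\big(D+\|\nabla p\|^2\big)\le\mathsf E(t').
$$

Define $\mathcal N(t)$ and $\mathcal R(t)$ as above, with $D(t)$ in place of $\|\nabla w\|^2$. Since $v$ is Lipschitz in space and time, the product rule and (5.2) give

$$
\mathcal N(t)\le\mathcal N(t')+\int_{t'}^t\mathcal R\qquad(t'\le t).\tag{5.7}
$$

**2.** Put $y=\|u-U\|_{-1}$, so that $|y'|\le\|\nabla(p-v)\|$. Let $\mathbf n$ be a smooth extension of $\nu$ with $|\mathbf n|\le1$. Then $\mathsf E\ge-\frac\sigma2(u,\operatorname{div}\mathbf n)$, while $\sigma|\Gamma|=-\frac\sigma2(U,\operatorname{div}\mathbf n)$. Hence, at all times,

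$$
\mathcal N\ge-C_1y.\tag{5.8}
$$

We also have $\mathcal R\le-\frac12D-\frac14\|\nabla p\|^2+C$. So we can fix $M$ such that

$$
\mathcal R\le-1-C_1\|\nabla(p-v)\|\qquad\text{whenever }D>M^2.\tag{5.9}
$$

Call such times *bad*, and all others *good*. Let $\delta$ be given by Proposition 4.1 for $M+1$ and the $\delta_*$ of Lemma 5.1. It can be chosen uniformly for the interfaces $\Gamma_t$.

**3.** Suppose that $u(t_0)=U(t_0)$ and $\mathsf E(t_0)=\sigma|\Gamma_{t_0}|$. This holds for $t_0=0$. By uniform continuity and the monotonicity of $\mathsf E$, the two $\delta$-conditions of Proposition 4.1 hold on $[t_0,t_0+t_1]\cap[0,T]$. Here $t_1>0$ does not depend on $t_0$.

At almost every good time in this interval, apply Proposition 4.1 along a subsequence that realizes $D(t)$. Its limit $w$ satisfies $\|\nabla w\|^2\le D(t)$. Lemma 5.1 gives $\mathcal N\ge cy^2$ and $\mathcal R\le C\mathcal N$.

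Together with (5.9), this shows $\mathcal R\le C\max\{\mathcal N,0\}$ almost everywhere. By (5.7) and Gronwall's lemma, $\mathcal N\le0$ on the interval. In particular $y=0$ at almost every good time.

Suppose that $y>0$ on an interval $(t',t)$ with $y(t')=0$. Almost all times in it are bad, so (5.7) and (5.9) give

$$
\mathcal N(t)\le-(t-t')-C_1y(t).
$$

This contradicts (5.8). Thus $u=U$ on $[t_0,t_0+t_1]\cap[0,T]$. Now $\mathcal N=0$ by (5.8), that is, $\mathsf E=\sigma|\Gamma_t|$. Finitely many repetitions cover $[0,T]$.

**4.** The energies are monotone in time and have a continuous limit, so they converge uniformly. From $u=U$ we get $\nabla p=\nabla v$. By (2.3) and (5.2), the $L^2(\mathcal D_T)$ norms of $\nabla w_\varepsilon$ converge to that of $\nabla v$, so the convergence is strong. The limit is unique, and therefore the whole sequence converges. $\square$

## 6. Pinning

We now replace (A) by

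**(C)** $\quad F_*:=\liminf_{\varepsilon\to0}\theta^{4/3}/\varepsilon\in(0,\infty]$.

In this section $m=0$, so $H=0$. The first step is to find barriers that are macroscopically convex.

**Lemma 6.1.** *There is $c_*>0$, depending only on $\rho$, with the following property. Assume (C), and fix a circular arc of curvature $k_0\in(0,c_*F_*)$ and length at most $\min\{\frac18,\frac1{16k_0}\}$. With probability tending to one, there is a curve $\gamma$ satisfying the hypotheses of Lemma 3.1 such that $\varepsilon\gamma$ is within $o(1)$ of the arc in $C^1$.*

*Proof.* Choose the frame in which the arc starts horizontally. Its angle in fast variables is $\alpha^*(s)=k_0\varepsilon s\le\frac1{16}$. Let $A,\delta>0$ be small constants, fixed below. Put $\ell_1=\theta^{-2/5}$, and let $\ell_2$ be an integer multiple of $\ell_1$ with $\theta\ell_2^{3/2}\to\delta$.

We build $\gamma$ from *pieces* of length $\ell_1$, grouped into *steps* of length $\ell_2$.

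**1.** *Pieces.* Let $0\le\chi\le1$ be smooth, supported in $(5R,\ell_1-5R)$ and equal to $1$ on $[6R,\ell_1-6R]$, with $|\chi'|\le1$. A piece starting at $y$ with frame $(\tau_0,\nu_0)$ and control $\iota\in\{0,1\}$ is defined by

$$
\sigma\kappa(s)=\chi(s)\Big(\theta\eta(y+s\tau_0,\nu_0)-\theta^{7/5}\Lambda^4-\iota\sigma A\ell_2^{-2}\Big)-(1-\chi(s))C_2b.\tag{6.1}
$$

The constant $C_2$ is chosen so that $C_2b\ge\theta|\eta|+4\beta$ on $\Omega_1$. Consecutive pieces join smoothly, and $|\kappa|+|\kappa'|\le Cb$ on $\Omega_1$.

Call the piece *regular* if

$$
\Big|\int_0^t\chi\,\eta(y+s\tau_0,\nu_0)\,ds\Big|\le\Lambda^2\ell_1^{1/2}\qquad\text{for all }t\le\ell_1.
$$

A regular piece deviates from its initial tangent by at most $C\theta^{4/5}\Lambda^2$ in angle and $C\theta^{2/5}\Lambda^2$ in position. On $\Omega_1$, the value of $\theta\eta$ on the curve thus differs from its value on the tangent by at most $C\theta^{7/5}\Lambda^3$. Since also $\beta\le C\theta^2\Lambda^3$, regular pieces satisfy (3.3).

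The angle changes along a piece by

$$
\frac\theta\sigma\int\chi\eta\,ds-\iota A\ell_1\ell_2^{-2}+O(\theta^{7/5}\Lambda^4\ell_1),\tag{6.2}
$$

where the error term is deterministic. Summed over a step, the errors are $O(\theta^{1/15}\Lambda^4/\ell_2)=o(1/\ell_2)$. This is where $\theta\le\Lambda^{-80}$ is used.

**2.** *Steps and independence.* In each step we construct two candidates from the current endpoint, one with $\iota=0$ and one with $\iota=1$ throughout. We then keep one of them. We abandon the construction if any of the following occurs:

- a piece is irregular;
- a candidate turns by more than $\Lambda^2/\ell_2$ within its step;
- $|\alpha|$ exceeds $\frac18$.

Until then, each piece uses only the noise in a vertical strip that stays at distance $2R$ from both of its endpoints. The endpoints of the two candidates differ by $O(\Lambda^2)\ll R$. So, along either candidate, each piece uses noise to the right of everything that determined its starting point and direction.

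Conditionally on that past, the first term in (6.2) is a centered Gaussian. By isotropy its variance is deterministic, and it is at most $C\theta^2\ell_1$. If the construction is abandoned, we replace the remaining terms by independent Gaussians with the same law.

Let $\Xi_\iota$ be $\ell_2$ times the total turn of candidate $\iota$. Given the previous steps, $\Xi_\iota$ is Gaussian with mean $-\iota A+o(1)$ and variance at most $C\delta^2$. Gaussian maximal inequalities bound the conditional probability of the first two reasons for abandoning by $Ce^{-c\Lambda^4}$, per piece or step. Since there are $O(L)$ pieces, their total probability tends to zero.

**3.** *The gain from choosing.* We show that, for suitable $A$ and $\delta$, there is $c_2>0$ with

$$
\mathbb E\big[\max\{\Xi_0,\Xi_1\}\mid\text{previous steps}\big]\ge2c_2-o(1).\tag{6.3}
$$

Let $\rho_1(z)=\int\rho(s,z)\,ds$. The function $\rho_1*q'^2$ is even and has nonzero second derivative. So there is an even $f_0\in C_c^\infty(\mathbb R)$ for which

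$$
\eta_0=(2\sigma)^{-1}(f_0*\rho_1*q'^2)'
$$

satisfies $\eta_0(0)=0$ and $\eta_0'(0)=-(3\pi/2)^2$. Consider

$$
h_\iota''=\eta_0(h_\iota)-\iota A,\qquad h_\iota(0)=h_\iota'(0)=0 .
$$

Then $h_0\equiv0$, and linearization gives $h_1'(1)=\frac{2A}{3\pi}+O(A^2)$. Fix $A$ so small that $4c_3:=h_1'(1)>0$.

Use Cartesian coordinates $(s,z)$ attached to the start of the step, and shift the white noise by

$$
f=(\theta\ell_2^2)^{-1}f_0(z)\,\mathbf 1_{[2R,\ell_2+R]}(s).
$$

This leaves the previous steps unchanged, and $\|f\|^2\le2\|f_0\|^2/\delta^2$. The shift adds $\ell_2^{-2}(\sigma\eta_0(z)+o(1))$ to $\theta\eta$ on the relevant part of each piece.

Measure arclength in units of $\ell_2$. Under the shifted law, the transversal displacement of candidate $\iota$ obeys the integrated equation for $h_\iota$, up to an error $o(1)$ and a martingale of variance at most $C\delta^2$. By Kolmogorov's inequality and Gronwall's lemma, with probability at least $\frac12$ the step is completed and

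$$
|\Xi_\iota-h_\iota'(1)|\le C\delta+o(1)\qquad(\iota=0,1).
$$

Fix $\delta$ so that the right-hand side is at most $c_3$. On this event $\Xi_1-\Xi_0\ge2c_3$. By the Cameron–Martin formula and the Cauchy–Schwarz inequality, its probability under the original law is at least

$$
p_0=\tfrac14\exp(-2\|f_0\|^2/\delta^2).
$$

Since $\max\{\Xi_0,\Xi_1\}=\Xi_0+(\Xi_1-\Xi_0)_+$, this proves (6.3) with $c_2=c_3p_0$.

**4.** *Steering.* Set $c_*=c_2\delta^{-4/3}$. Then $k_0\varepsilon\ell_2^2\le c_2$ for small $\varepsilon$. Let $\Delta_j=\ell_2(\alpha-\alpha^*)$ at the end of step $j$. If $\Delta_j<0$, keep in the next step the candidate with the larger turn. Otherwise keep candidate $1$.

The conditional drift of $\Delta_j$ is at least $c_2/2$ in the first case, and at most $-A/2$ in the second. The increments have uniformly Gaussian tails. Hence, for a small fixed $t>0$,

$$
\mathbb E[\cosh(t\Delta_{j+1})\mid\text{previous steps}]\le(1-c)\cosh(t\Delta_j)+C .
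$$

It follows that $\sup_j\mathbb E\cosh(t\Delta_j)\le C$. So $\max_j|\Delta_j|\le\Lambda^3$ with probability at least $1-CLe^{-t\Lambda^3}\to1$.

Consequently $|\alpha-\alpha^*|\le C\Lambda^3/\ell_2\to0$ along the curve. This also excludes the third reason for abandoning, and proves the lemma. $\square$

Our second main result follows by gluing finitely many of these barriers.

**Theorem 6.2.** *Assume (C). Let $P$ be a smooth open set with $\Gamma=\partial P\neq\emptyset$ and $\max_\Gamma|\kappa|<c_*F_*$, and let $U=2\cdot\mathbf 1_P-1$. There are numbers $\delta_\varepsilon\to0$ such that, with probability at least $1-\delta_\varepsilon$, equation (1.1) has a stationary solution with $w_\varepsilon=0$ and*

$$
\|u_\varepsilon-U\|_{L^1}+\big|\mathcal E_\varepsilon(u_\varepsilon)-\sigma|\Gamma|\big|\le\delta_\varepsilon .
$$

*If $\theta/\varepsilon^{3/4}\to\infty$, this applies to every smooth interface.*

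*Proof.* **1.** Fix $k_0$ with $\max|\kappa|<k_0<c_*F_*$. Let $t>0$ be so small that the curvature of $\{z=t\}$ is less than $k_0$ in modulus. For $x\in\{z=t\}$, take the disc of radius $1/k_0$ that is tangent to this curve at $x$ from the side $z>t$. Let $D_x$ be its intersection with $B_r(x)$.

For $r$ small there is $t'\in(0,\min\{t,r\}/3)$ such that, for all $x$,

$$
D_x\subset\{z\ge t\},\qquad\overline{D_x}\cap\partial B_r(x)\subset\{z>t+3t'\}.
$$

Finitely many of the open sets $D_{x_i}$ cover $\{t+t'\le z\le t+2t'\}$. Apply Lemmas 6.1 and 3.1 to the corresponding arcs of length $4r$ centered at $x_i$. With probability tending to one, we obtain subsolutions $\phi_i-\beta$ of $w=0$ on $B_r(x_i)$.

On $\{z\le t+2t'\}$, let $u_-$ be the maximum of $-1-\beta$ and these functions. On $\{z>t+t'\}$, let $u_-=1-\beta$. The two definitions agree on the overlap, by the covering property and because $|\phi_i|\le1$. In $\{z\le t+2t'\}$, each $\phi_i$ equals $-1$ near $\partial B_r(x_i)$.

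The constants $\pm1-\beta$ are subsolutions too. So $u_-$ is locally a maximum of finitely many subsolutions, and hence a Lipschitz weak subsolution. It satisfies

$$
u_-\le1-\beta,\qquad u_-=-1-\beta\ \text{ on }\{z<t/2\},\qquad u_-=1-\beta\ \text{ on }\{z>2t\}.
$$

The same construction for the complement of $P$, with the sign reversed, gives a supersolution $u_+\ge u_-$.

**2.** Let $u_\varepsilon$ minimize $\mathcal E_\varepsilon$ over $\{u\in H^1:u_-\le u\le u_+\}$. A minimizer between a weak subsolution and a weak supersolution solves the Euler–Lagrange equation [24, Theorem I.2.4]. So $w_\varepsilon=0$.

The barriers give $\|u_\varepsilon-U\|_{L^1}\le Ct+o(1)$. The profile $q(z/\varepsilon)$, cut off so that it equals $U$ for $|z|\ge t/2$, is a competitor. Hence $\mathcal E_\varepsilon(u_\varepsilon)\le\sigma|\Gamma|+o(1)$.

Let $t\to0$ slowly with $\varepsilon$. The Modica–Mortola lower bound gives the reverse inequality for the energy. $\square$

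**Corollary 6.3.** *The condition $\theta=o(\varepsilon^{3/4})$ in Theorem 5.2 cannot be weakened. If it fails, then along a sequence $\varepsilon\to0$ there are data, well prepared in probability for a smooth set, whose solutions converge in probability to an evolution that is not a Mullins–Sekerka flow.*

*Proof.* Pass to a sequence on which (C) holds. Apply Theorem 6.2 to

$$
P=\{0<x_2-c\sin(2\pi x_1)<\tfrac12\}
$$

with $c>0$ small. The limit is constant in time. By (5.2), a stationary solution of (5.1) has $\nabla v=0$ and therefore constant curvature. The boundary of $P$ does not have constant curvature. $\square$

**Remark 6.4.** Theorem 6.2 constructs particular pinned solutions. It does not assert that all well-prepared solutions are frozen, and we do not identify the limiting dynamics when $\theta^{4/3}/\varepsilon$ has a finite positive limit. The proofs are two-dimensional, since the barriers are obtained from ordinary differential equations.
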